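\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\tr}{^{\mathsf T}}
\newcommand{\sq}{^{[2]}}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\len}{length}

\begin{document}
\title{Defining $G(R)$ with its centre}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finitely generated Chevalley group $G(R)$ of rank at least $2$ is bi-interpretable with the commutative ring $R$ whenever its centre is a $2$-group, as it always is outside types $A_n$ and $E_6$. Neither adjointness nor finite elementary width is needed. In particular, all the groups $G(\Z[x_1,\dots,x_d])$ of rank at least $2$ are bi-interpretable with arithmetic, and each is determined among finitely generated groups by one sentence.
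\end{abstract}
\maketitle

\section{Introduction}

The $R$-points of a Chevalley-Demazure group scheme $G$ are cut out by polynomial equations, so first-order statements about $G(R)$ translate into statements about the ring $R$. Segal and Tent \cite{ST} showed that in rank at least $2$ the translation can often be reversed, in the strong sense that $R$ and $G(R)$ are \emph{bi-interpretable}. Their theorem concerns integral domains (with at least two units in types $E_n$ and $F_4$), and it requires that $G$ be adjoint or that $G(R)$ have finite width in its root elements. This leaves undecided such basic examples as $\SL_4(\Z[x])$ and $\Sp_4(\Z[x])$. The obstacle is the centre: the conjugation action of a matrix does not distinguish it from its negative.

\begin{theorem}\label{main}
Let $G$ be a simple Chevalley-Demazure group scheme of rank at least two, of any isogeny type, and let $R$ be a commutative ring such that $G(R)$ is finitely generated. If $G$ has type $A_n$ or $E_6$, suppose that the centre of $G(R)$ is a $2$-group. Then $R$ and $G(R)$ are bi-interpretable.
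\end{theorem}

We say that a group satisfies \emph{the centre condition} if its centre is a $2$-group, possibly trivial or infinite. For $G(R)$ this is automatic in the remaining types, and it holds in all types if $R$ is a subring of $\RR$.

From now on $G$ is simple, with root system $\Phi$ of rank at least $2$. Rings are commutative, and $E(R)$ is the subgroup of $G(R)$ generated by the root elements $x_\alpha(r)$. Definitions and interpretations may use parameters.

For simply connected groups there is an exact criterion.

\begin{theorem}\label{iff}
Let $G$ be simply connected and $R$ a finitely generated ring, and assume the centre condition. Then $G(R)$ is bi-interpretable with $R$ if and only if it has trivial centre or only finitely many subgroups of index $2$.
\end{theorem}

A finitely generated group is \emph{QFA} if one first-order sentence determines it among finitely generated groups. In \S\ref{appl} we prove Theorem \ref{iff} and

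\begin{corollary}\label{qfa}
Let $R$ be an infinite integral domain and let $E(R)\le\Gamma\le G(R)$, where $\Gamma$ is finitely generated and satisfies the centre condition. Then $\Gamma$ is bi-interpretable with $R$ and with the ring $\Z$, and is QFA. This applies to $\Gamma=G(\Z[x_1,\dots,x_d])$ for all $G$ and $d$.
\end{corollary}

The closest earlier work is that of Bunina and Gvozdevsky \cite{BG}; see also \cite{Bu} for local rings. Over arbitrary rings, with $2$ or $6$ invertible in certain types, they establish bi-interpretability for central quotients of Chevalley groups. They do the same for $G(R)$ itself if it is boundedly generated by commutators, $m$th powers and a finite set, $m$ being the exponent of the centre of $G$, and they give a counterexample with infinite centre. They leave open the case of a non-trivial finite centre, and ask whether $G(\Z[x_1,\dots,x_d])$ has this bounded generation property. Our structural result answers that question when $m$ is a power of $2$.

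\begin{theorem}\label{width}
Let $G$ be simply connected and not of type $G_2$, and let $m$ be a power of $2$. There is a number $L=L(G,d,m)$ such that every element of $G(\Z[x_1,\dots,x_d])$ is the product of one $m$th power and at most $L$ root elements.
\end{theorem}

Type $G_2$ has trivial centre, so its omission costs us nothing.

The proof occupies \S\S\ref{patch}--\ref{quad}, which are not needed for reading \S\S\ref{bi}--\ref{appl}. A patching argument reduces the problem to elements of $\SL_2$. We encode such an element by a large symmetric matrix, and show that a perturbation of bounded rank changes the element by boundedly many squares and root elements. We then show that the matrix is, up to such a perturbation, a sum of two equal blocks. This step needs a uniform bound for the dimension of anisotropic quadratic forms over function fields over $\Q(i)$. We know of no published unconditional bound (cf. \cite{LPS}), so one is proved in \S\ref{quad}.

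\medskip
\textbf{Central elements of odd order.} We have not been able to remove the centre condition from Theorem \ref{main}. It would suffice to have Theorem \ref{width} for odd $m$, but our method is tied to quadratic forms.

\section{Bi-interpretation}\label{bi}

Here we derive Theorem \ref{main} from Theorem \ref{width}. Let $E(R)\le\Gamma\le G(R)$, and suppose that the set of matrices $\Gamma$ is definable in $R$. Let $K$ be the centre of $\Gamma$ and put $U_\alpha=x_\alpha(R)$.

We use the double centralizer theorem of Bunina, Myasnikov and Plotkin \cite{BMP}, which holds over every ring:
\begin{quote}
\emph{Let $\alpha$ be a root, long if $\Phi=C_n$. The centralizer in $\Gamma$ of those $x_\beta(1)$ that commute with $x_\alpha(1)$ is $U_\alpha K$.}
\end{quote}
Applied to two opposite roots, it shows that an element of $G(R)$ commuting with all $x_\beta(1)$ is central. The centre of $G(R)$ is the kernel of $G(R)\to G_{\rm ad}(R)$ \cite{AH}. Hence $K$ is the kernel of $\Gamma\to G_{\rm ad}(R)$, and has finite exponent $m$.

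The subgroup $E(R)$ is normal in $G(R)$ for every $R$ \cite{Ta}. Applying this over the ring $\Z[G][r]$ and specializing, we get:
\begin{equation}\label{normal}
\text{every $G(R)$-conjugate of a root element is a product of $L_0$ root elements,}
\end{equation}
where $L_0$ depends only on $G$.

The next result is the method of \cite{ST} and \cite{BG}, in the generality that \cite{BMP} allows.

\begin{proposition}\label{crit}
If $\Gamma$ is boundedly generated by commutators, $m$th powers and a finite set, then $\Gamma$ is bi-interpretable with $R$.
\end{proposition}

\begin{proof}
\emph{Interpreting $R$ in $\Gamma$.} Each $U_\gamma K$ is definable. This needs checking only for short roots of $C_n$. Let $\alpha$ (short) and $\beta$ be simple roots of a $C_2$-subsystem. The set
\[
\{[x_\alpha(1),u]\mid u\in U_\beta K\}\cdot U_\beta U_{2\alpha+\beta}K=U_\beta U_{\alpha+\beta}U_{2\alpha+\beta}K
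\]
is definable. An element $g$ of it lies in $U_{\alpha+\beta}K$ exactly when $[g,x_\alpha(1)]\in U_{2\alpha+\beta}K$ and $[g,x_{-\alpha}(1)]\in U_\beta K$.

In any type, let $\alpha,\beta$ be adjacent simple roots, of different lengths if there are two lengths. The $U_{\alpha+\beta}$-component of $[x_\alpha(r),x_\beta(s)]$ is $x_{\alpha+\beta}(\pm rs)$. This component is definable modulo $K$, since factorization in $K\prod_{\gamma>0}U_\gamma$ is unique. Root subgroups of equal length are conjugate under Weyl group representatives, which change the parameter by a sign. So all the maps $x_\gamma(r)K\mapsto x_\delta(r)K$ are definable, and so is the multiplication of a copy $R'=U_\alpha K/K$ of $R$. The isomorphism $r\mapsto r'=x_\alpha(r)K$ is definable in $R$, because $x_\alpha$ is polynomial.

\emph{The definable isomorphism.} It remains to define in $\Gamma$ the induced isomorphism $\theta:\Gamma\to\Gamma'\le G(R')$. For $g\in\Gamma$ and $h\in\Gamma'$, consider the first-order condition that for each root $\gamma$ there are roots $\beta_i$ and elements $r_i'\in R'$ ($i\le L_0$) with
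\[
x_\gamma(1)^g\in\prod x_{\beta_i}(r_i)K,\qquad x_\gamma(1')^h=\prod x_{\beta_i}(r_i').
\]
By (\ref{normal}) it holds if $h\in\theta(gK)$. Conversely, it makes the image of $g\theta^{-1}(h)^{-1}$ in $G_{\rm ad}(R)$ commute with every $x_\gamma(1)$, so that $h\in\theta(gK)$.

Thus the relation $h\in\theta(gK)$ is definable. It implies $\theta(g^m)=h^m$, and it determines $\theta$ on commutators in the same way. On a finite set $\theta$ is definable using parameters. Being a homomorphism, it is definable on $\Gamma$.
\end{proof}

If $K=1$ the hypothesis is empty. So centreless groups $G(R)$ are covered for every ring $R$, and we may assume that $\Phi\ne G_2$. Then every root belongs to a closed subsystem of type $A_2$ or $C_2$.

\begin{lemma}\label{elem}
If $R$ is finitely generated and $m$ is a power of $2$, then $E(R)$ is boundedly generated by commutators, $m$th powers and a finite set.
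\end{lemma}

\begin{proof}
Let $r_1,\dots,r_d$ generate $R$. By \cite{Sv},
\begin{equation}\label{stav}
G_{\rm sc}(\Z[x_1,\dots,x_d])\text{ is generated by root elements,}
\end{equation}
so this group maps onto $E(R)$. In view of Theorem \ref{width} we need only treat root elements. In $A_2$ these are commutators.

In $C_2$, take simple roots $\alpha$ (short) and $\beta$, put $\ell=x_{2\alpha+\beta}$, and write $\equiv$ for equality up to boundedly many commutators. The formulae for $[x_\alpha(1),x_{\alpha+\beta}(s)]$ and $[x_\alpha(r),x_\beta(s)]$ give
\[
\ell(2s)\equiv1,\qquad x_{\alpha+\beta}(rs)\equiv\ell(r^2s).
\]
Hence $x_{\alpha+\beta}(s)\equiv\ell(s)$ and $\ell((r^2-r)s)\equiv1$. So $\ell(s)\equiv1$ for $s$ in the ideal generated by $2$ and the $r_i^2-r_i$. This ideal has finite index, and every root element is $\equiv\ell(s)$ for some $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
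More generally, let $\Gamma$ as above be finitely generated and satisfy the centre condition. The entries of a finite symmetric generating set generate $R$, because $x_\alpha$ is a closed immersion. By \cite{HV}, $G_{\rm sc}(R)/E_{\rm sc}(R)$ is nilpotent when $R$ is Noetherian of finite dimension. The cokernel of $G_{\rm sc}(R)\to G(R)$ embeds in $H^1_{\rm fppf}(R,\ker(G_{\rm sc}\to G))$, so it is abelian of finite exponent. Therefore $\Gamma/E(R)$ is finitely generated and virtually nilpotent, hence a product of finitely many cyclic groups. Now apply Lemma \ref{elem} and Proposition \ref{crit}.
\end{proof}

\section{Applications}\label{appl}

\begin{proof}[Proof of Theorem \ref{iff}]
We may assume that $\Gamma=G(R)$ has a central involution $z$. Suppose that $\Gamma/\Gamma^2$ is finite. The lower central factors of the nilpotent group $N=\Gamma/E(R)$ are quotients of tensor powers of $N^{\rm ab}$, so they are finite modulo $m$th powers. Thus $N$ is boundedly generated by $m$th powers and a finite set, and Lemma \ref{elem} and Proposition \ref{crit} apply.

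If $\Gamma/\Gamma^2$ is infinite, there are uncountably many homomorphisms $\chi:\Gamma\to\langle z\rangle$ with $\chi(z)=1$, and each gives an automorphism $g\mapsto g\chi(g)$. But a countable group bi-interpretable with a finitely generated ring has only countably many automorphisms: one that fixes the parameters and representatives of the ring generators is trivial on the interpreted ring, and hence on the group.
\end{proof}

\begin{proof}[Proof of Corollary \ref{qfa}]
As before, $R$ is finitely generated. By \cite{AKNS}, an infinite finitely generated domain is bi-interpretable with $\Z$. So every finitely generated group of matrices over $R$ is definable in $R$, and \S\ref{bi} applies to $\Gamma$. A finitely generated group bi-interpretable with $\Z$ is QFA (Kh\'elif; see \cite{AKNS}).

For $R=\Z[x_1,\dots,x_d]$ we have $R^*=\{\pm1\}$ and $\mathrm{Pic}\,R=0$. So $G(R)$ satisfies the centre condition, and by (\ref{stav}) it contains $E(R)$ with finite index. The latter is finitely generated; it even has property (T) \cite{EJK}.
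\end{proof}

\section{Patching}\label{patch}

In \S\S\ref{patch}--\ref{double}, $G$ is simply connected and $R=\Z[x_1,\dots,x_d]$, where we may take $d\ge1$. \emph{Bounded} means bounded in terms of $G$, $d$ and any bounds in the hypotheses. No bound depends on degrees or coefficients of polynomials.

Write $g\approx h$ if $g^{-1}h$ is a product of boundedly many root elements. By (\ref{normal}), this relation respects products of bounded length. Let $\varphi_\alpha:\SL_2\to G$ be the homomorphism attached to a root $\alpha$. For $\Psi\subseteq\Phi$ and a ring $B$, call an element of $G(B)$ \emph{$\Psi$-small} if it is a product of boundedly many root elements, squares, and elements of the groups $\varphi_\alpha(\SL_2(B))$, $\alpha\in\Psi$. \emph{Small} means $\emptyset$-small.

We start with a bounded version of the Quillen--Suslin local-global principle.

\begin{lemma}\label{dil}
Let $B$ be a domain and $0\neq s\in B$. If $\gamma\in G(B_s[y])$ satisfies $\gamma(0)=1$ and $\gamma\approx1$, then for large $N$ we have $\gamma(s^Ny)\approx1$ in $G(B[y])$.
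\end{lemma}

\begin{proof}
Without the bound, this is the usual dilation lemma \cite{Ta}, \cite{PS}. Write $\gamma=\prod x_{\alpha_i}((u_i+yv_i)/\sigma)$, where $\sigma$ is a power of $s$, $u_i\in B$ and $v_i\in B[y]$. Regard $\sigma,u_i,v_i$ as indeterminates. The usual lemma writes some $\gamma(\sigma^ky)\gamma(0)^{-1}$ as a product of root elements over $\Z[\sigma,u_i,v_i,y]$, whose length depends only on the sequence $(\alpha_i)$. Now specialize, sending $v_i$ to $v_i(\sigma^ky)$.
\end{proof}

\begin{lemma}\label{lg}
Let $B$ be a domain and $\gamma\in G(B[t])$. Let $s_1,\dots,s_k$ be boundedly many non-zero elements generating the unit ideal of $B$.

\emph{(i)} If $\gamma\approx1$ over each $B_{s_i}[t]$, then $\gamma(1)\approx\gamma(0)$.

\emph{(ii)} If $\gamma(0)=1$, then $h\gamma(1)\approx\gamma(1)h$ for all $h\in G(B)$.

\emph{(iii)} If $\gamma$ is $\Psi$-small over each $B_{s_i}[t]$, then $\gamma(1)\gamma(0)^{-1}$ is $\Psi$-small.
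\end{lemma}

\begin{proof}
Put $\partial\gamma(t,y)=\gamma(t+y)\gamma(t)^{-1}$. Given $N$, write $1=\sum r_is_i^N$ and $t_j=\sum_{i<j}r_is_i^N$. Then
\begin{equation}\label{tele}
\gamma(1)\gamma(0)^{-1}=\partial\gamma(t_k,s_k^Nr_k)\cdots\partial\gamma(t_1,s_1^Nr_1).
\end{equation}
Part (i) follows from Lemma \ref{dil} over $B[t]$.

(ii) Over a local ring $G=E$ \cite{A}. So the generic element of $G(\Z[G])$ is elementary on each member of a fixed finite cover by principal open sets. Pulling this back gives a bounded cover of $\mathrm{Spec}\,B$ on which $h\approx1$. On this cover $[h,\gamma]\approx1$ by (\ref{normal}), and (i) applies to $[h,\gamma]$.

(iii) Let $s=s_i$ and $f,f'\in G(B_s[t])$. Apply (ii) to the path $\tau\mapsto\partial f'(t,\tau y)$ over $B_s[t,y]$. It gives
\[
\partial(ff')=\partial f\cdot f(\partial f')f^{-1}\approx\partial f\cdot\partial f'.
\]
Hence $\partial\gamma=e\prod\delta_j$, where $e\approx1$ and each of the boundedly many $\delta_j$ is either $(\partial f)^2$ with $f\in G(B_s[t])$, or $\varphi_\alpha(\partial f)$ with $f\in\SL_2(B_s[t])$, $\alpha\in\Psi$. Each $\partial f$, and so also $e$, is trivial at $y=0$. Replacing $y$ by $s^Ny$ clears the denominators of the $\partial f$, and Lemma \ref{dil} deals with $e$. Conclude by (\ref{tele}).
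\end{proof}

Call a closed set $\cZ\subseteq\A^n_R$ \emph{thin} if, for every homomorphism from $R$ to a field $k$, the fibre $\cZ_k$ has codimension at least $2$ in $\A^n_k$ and misses some point of $k^n$. The number $n$ need not be bounded. An $R$-algebra $B$ \emph{avoids} $\cZ$ if $\A^n_R\setminus\cZ$ has a $B$-point.

\begin{proposition}\label{thin}
Let $g\in G(R)$ and let $\cZ$ be thin. If $g$ is $\Psi$-small, with one bound, over all factorial $R$-algebras that avoid $\cZ$, then $g$ is $\Psi$-small.
\end{proposition}

\begin{proof}
The ideal of $\cZ$ in $\Z[x_1,\dots,x_d,v_1,\dots,v_n]$ has height at least $2$. Passing from an ideal to its ideal of leading coefficients in the last variable does not lower the height (\cite{La}, III.3). Doing this $n+d$ times, we find a polynomial $f$ vanishing on $\cZ$ whose lexicographically leading coefficient is $1$. Suppose that monic polynomials in $t$ are substituted for the successive variables, each degree exceeding $\deg f$ times the previous one. Then $f$ becomes monic. Fix such degrees $2\le e_1<\dots<e_d$ and put
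\[
\xi_i(t)=t^{e_i}-t+tx_i\in R[t],\qquad \gamma(t)=g(\xi(t)).
\]
Thus $\gamma(1)=g$ and $\gamma(0)\in G(\Z)$.

Let $\mathcal P$ be a finite set of maximal ideals of $R$. We claim that there are monic $v_j(t)\in R[t]$, with degrees growing as above, such that the curve $(\xi(t),v(t))$ misses $\cZ$ modulo each $\mathfrak m\in\mathcal P$.

Fix $\mathfrak m$, with finite residue field $k$, and pull $\cZ$ back along $\xi$ to $\cZ'\subseteq\A^1_k\times\A^n$. Then $\dim\cZ'\le n-1$. By B\'ezout's theorem there is an $N_0$ such that any linear section of a fibre of $\cZ'\to\A_k^1$ has at most $N_0$ components. At each of the finitely many closed points $\tau\in\A^1_k$ with $|k(\tau)|\le N_0$, prescribe a value $v(\tau)$ outside the fibre, and discard that fibre.

Now choose $v_1(t),\dots,v_n(t)$ in turn, so that the hypersurface $v_j=v_j(t)$ contains no component of the part of $\cZ'$ cut out by the earlier ones. A component dominating $\A^1_k$ excludes at most one polynomial. The others exclude at most $N_0<|k(\tau)|$ values at each of finitely many points $\tau$. So by the Chinese remainder theorem $v_j(t)$ can be taken monic of any large degree. After $n$ steps nothing is left of $\cZ'$. Doing this with the same degrees for all $\mathfrak m\in\mathcal P$, and lifting to $R[t]$, proves the claim.

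Since $f(\xi(t),v(t))$ is monic, the inverse image of $\cZ$ in $\mathrm{Spec}\,R[t]$ is finite over $R$. Its image in $\mathrm{Spec}\,R$ is closed and misses $\mathcal P$. So there is an $s$ outside all members of $\mathcal P$ such that $R_s[t]$, made into an $R$-algebra by $\xi$, avoids $\cZ$. Hence $\gamma$ is $\Psi$-small over $R_s[t]$.

Choose such elements $s_1,s_2,\dots$ successively, with $s_{j+1}$ outside all minimal primes of $(s_1,\dots,s_j)$. After at most $d+2$ steps they generate $R$. By Lemma \ref{lg}(iii), $g\gamma(0)^{-1}$ is $\Psi$-small. Finally $\gamma(0)\approx1$, as $G(\Z)$ has finite elementary width \cite{Tv}.
\end{proof}

Our first use of this is a weak form of the bounded reduction theorems of Vaserstein and Gvozdevsky (see \cite{Gv}).

\begin{proposition}\label{red}
Every $g\in G(R)$ is $\Phi$-small.
\end{proposition}

\begin{proof}
Let $\mathbf B$ be the standard Borel subgroup. Let $P_1,\dots,P_N$ be the minimal parabolic subgroups given by a reduced word for the longest element $w_0$, and consider the Bott--Samelson morphism
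\[
(P_1\times\dots\times P_N)/\mathbf B^N\to G/\mathbf B.
\]
It is proper, and an isomorphism over the big cell. Over each field its source is irreducible, so the closed set $Y$ over which it has infinite fibres has codimension at least $2$ there. Away from $Y$ the morphism is finite and birational, hence an isomorphism.

Over a factorial ring $B$, torsors under $\mathbf B^N$ are trivial. So an element of $G(B)$ whose image in $G/\mathbf B$ misses $Y$ belongs to $P_1(B)\cdots P_N(B)$. It is then $\Phi$-small, since the torus is the product of the simple coroots.

Put $e(v',v'')=e'(v')u(v'')n_{w_0}$. Here $u$ parametrizes the unipotent radical of $\mathbf B$, and $e'$ is a product of root elements with independent parameters, long enough to take a representative of each Weyl group element as a value. Over any field, $(v',v'')\mapsto ge(v',v'')\mathbf B$ is onto on rational points, and is an open immersion for each fixed $v'$. So the inverse image $\cZ$ of $Y$ is thin. As $e\approx1$, Proposition \ref{thin} applies.
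\end{proof}

\section{Symmetric matrices}\label{symm}

Let $T$ be a symmetric $M\times M$ matrix over a ring and $w$ a column vector. We say that $(T,w)$ \emph{represents} the row
\[
(a,b)=(\det T,\ w\tr\adj(T)w).
\]
Reduction modulo maximal ideals shows that this row is unimodular if and only if the matrix $(T\,|\,w)$ has rank $M$ at every prime. Write $w\sq=ww\tr$. Standard determinant identities give:
\begin{enumerate}
\item[(a)] $(T+cw\sq,w)$ represents $(a+cb,b)$;
\item[(b)] if $(T,w')$ represents $(a,b')$, then $bb'\equiv(w\tr\adj(T)w')^2 \pmod a$.
\end{enumerate}
By a \emph{move} between unimodular rows we mean a passage from $(a,b)$ to $(a+cb,b)$, or to $(a,b')$ with $b'\equiv bc^2\pmod a$. The two rows in (b) are related by a move if both are unimodular.

Theorem \ref{width} rests on the next two propositions. The first is proved in \S\ref{double}.

\begin{proposition}\label{doub}
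Let $(a,b)$ be a unimodular row over $R$. There are $h\in\SL_2(R)$ and pairs $(T,w)$, $(T',w')$ of the same size $M\ge2$, representing $(a,b)$ and the first row of $h^2$, such that
\begin{equation}\label{pert}
T'-T=WDW\tr
\end{equation}
for some matrix $W$ and some symmetric matrix $D$ of bounded size.
\end{proposition}

\begin{proposition}\label{moves}
Let $(T,w)$ and $(T',w')$ have size $M\ge2$ and represent unimodular rows over $R$. Suppose that \emph{(\ref{pert})} holds with $D$ symmetric of bounded size. Then there is a thin set $\cZ$ such that, over any $R$-algebra avoiding $\cZ$, the two rows are joined by boundedly many moves.
\end{proposition}

\begin{proof}
We build a path of bounded length from $T$ to $T'$, over a polynomial ring on $R$, whose steps have the form $S\to S+cy\sq$. Call such a step \emph{good} at a point if $(S\,|\,y)$ has rank $M$ there. This condition is symmetric in the two ends, and forces both to have corank at most $1$. Let $\cZ$ be the set where some step is not good. By (a) and (b), it is enough to make $\cZ$ thin.

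\emph{The path.} Adjoin $w$, $w'$ and two standard basis vectors to the columns of $W$, and let $l$ be the resulting number of columns. With variables $\lambda,\lambda'$ put
\[
U=T+\lambda w\sq,\qquad U'=T'+\lambda'(w')\sq,
\]
so that $U'-U=WD_0W\tr$ for a symmetric $D_0$. Take scalar variables $c_j$ and columns $\xi_j$ of $l$ variables ($j\le2l$), and put $D_j=D_0-\sum_{i\le j}c_i\xi_i\sq$. Then
\[
U'-U=\sum_{j\le 2l}c_j(W\xi_j)\sq+WD_{2l}W\tr.
\]
Expand the last term as a combination of matrices $y\sq$, where $y$ is a column of $W$ or a sum of two, with coefficients linear in $D_{2l}$. Then, with two columns $z,z'$ of new variables, substitute
\[
y\sq=(y+z)\sq+(y+z')\sq+(z+z')\sq-(y+z+z')\sq-z\sq-(z')\sq.
\]
This gives a path $U=U_0,\dots,U_p=U'$ of bounded length with $U_j=U_{j-1}+c_jw_j\sq$. In every fibre, each $w_j$ is non-zero outside a set of codimension at least $2$.

Finally take new scalar variables $\mu_i$ and columns of variables $z_i$ ($i\le p+2$). Put $P_j=\sum_{i\le j}\mu_iz_i\sq$ and $P=P_{p+2}$. Our path is
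\[
T,\ U,\ U+P_1,\dots,U+P,\ U_1+P,\dots,U'+P,\dots,U'+P_1,\ U',\ T'.
\]

\emph{Codimension.} Work in a geometric fibre. The first and last steps are good everywhere. Suppose that the step from $U+P_{i-1}$ to $U+P_i$ is the first that is not good. Then $\det(U+P_{i-1})=0$, and $z_i$ is orthogonal to the one-dimensional kernel. The determinant does not involve $z_i$, and it is a non-zero polynomial, as we see from (a) on setting $\mu=0$. So this happens in codimension at least $2$. The same applies with $U'$ in place of $U$.

For the step from $U_{j-1}+P$ to $U_j+P$, fix all variables except the $\mu_i,z_i$, with $w_j\ne0$. If the step is not good, there is a point $y$ in the projective space $\mathbb P(w_j^\perp)$, of dimension $M-2$, such that
\[
\sum_i\mu_i(z_i\tr y)z_i=-U_{j-1}y.
\]
Fix $y$. Where $\mu_i(z_i\tr y)\ne0$, this equation confines $(\mu_i,z_i)\in\A^{M+1}$ to a curve once the other variables are given, so it has codimension at least $M$. The vanishing of all the $\mu_i(z_i\tr y)$ has codimension $p+2$, and then $y$ must lie in $\mathbb P(\ker U_{j-1})$, of dimension at most $p$. Letting $y$ vary, we get codimension at least $2$ in both cases.

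\emph{A rational point.} Work over any field. Set $\mu=0$, and choose $\lambda,\lambda'\in\{0,1\}$ so that $U$ and $U'$ are invertible. A step that starts at an invertible matrix is good. So it suffices to choose the $c_j,\xi_j$ so that the steps $U_0\to\dots\to U_{2l}$ are good and $D_{2l}=0$.

Suppose that $D_j\ne0$. If $U_j$ is singular, let $y$ span its kernel. Then $WD_jW\tr y=U'y\ne0$, and the choice $\xi_{j+1}=D_j\eta$ gives a good step whenever $\eta\tr D_jW\tr y\neq0$. So, whether or not $U_j$ is singular, every $\eta$ outside a certain hyperplane gives a good step with $\xi_{j+1}\ne0$.

If $D_j$ is not alternating, the vectors with $\eta\tr D_j\eta\ne0$ span the space. Take one outside the hyperplane and put $c_{j+1}=(\eta\tr D_j\eta)^{-1}$; then $\rk D_{j+1}<\rk D_j$. If $D_j$ is alternating, take $c_{j+1}=1$; then $D_{j+1}$ is not alternating and $\rk D_{j+1}\le\rk D_j$. We reach $D_j=0$ within $2l$ steps, and set the remaining $c_j$ to $0$.
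\end{proof}

\begin{proof}[Proof of Theorem \ref{width}]
Let $\sigma(a,b)$ denote any matrix in $\SL_2$ with first row $(a,b)$. Up to $\approx$, its image under $\varphi_\alpha$ depends neither on the choice nor on elementary operations on the row. Let $\varphi$ be a root homomorphism into $\SL_3$, and let $\varphi_s,\varphi_l$ be those for a short and a long root of $\Sp_4$. The Appendix shows that, over any ring,
\begin{align}
\varphi\sigma(a,bc)&\approx\varphi\sigma(a,c)\cdot\varphi\sigma(a,b),\label{menA}\\
\varphi_l\sigma(a,bc^2)&\approx\varphi_s\sigma(a,c)\cdot\varphi_l\sigma(a,b).\label{menC}
\end{align}
By (\ref{menC}), $\varphi_s\sigma(a,c)\approx\varphi_l\sigma(a,c^2)$, and it follows that $\varphi_s$ also satisfies (\ref{menA}).

So under $\psi=\varphi$ or $\varphi_s$, a move amounts to multiplication by a square, up to $\approx$. Let $(a,b)$ be unimodular over $R$ and take $h$ from Proposition \ref{doub}. Propositions \ref{moves} and \ref{thin} show that $\psi(\sigma(a,b)h^{-2})$ is small. Hence all elements of $\psi(\SL_2(R))$ are small. Using (\ref{menC}), the same argument shows that elements of $\varphi_l(\SL_2(R))$ are $\Psi$-small, where $\Psi$ consists of the short root. So they too are small.

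Every $\varphi_\alpha$ factors through $\SL_3$ or $\Sp_4$. By Proposition \ref{red}, every $g\in G(R)$ is therefore small. Lemma \ref{lg}(ii), applied to $g(tx)g(0)^{-1}$, together with $g(0)\approx1$, shows that any two elements of $G(R)$ commute up to $\approx$. Thus $g\approx g_1^2$ for some $g_1$. Repeat $\log_2m$ times.
\end{proof}

\section{Doubling}\label{double}

The \emph{rank} of a quadratic form $q$ will mean the rank of its polar form $b(x,y)=q(x+y)-q(x)-q(y)$. We use the following case of \cite{EE}, Theorem A.
\begin{quote}
$(*)$ \emph{Let $f:V\to V'$ be a map of finitely generated projective modules over a Noetherian ring $S$, of rank greater than $\dim S$ at every prime. If $(a,f(v_0))\in S\oplus V'$ is unimodular, then $f(v)$ is unimodular for some $v\in v_0+aV$.}
\end{quote}
By a suitable choice of $a$, we can prescribe $v$ modulo finitely many maximal ideals, provided that the prescribed values of $f(v)$ are non-zero.

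\begin{lemma}\label{onto}
There is a bounded $\rho$ with the following property. Let $S$ be a quotient of $R[i]=\Z[i][x_1,\dots,x_d]$ and $V$ a finitely generated projective $S$-module. If $q$ is a quadratic form on $V$ of rank at least $\rho$ at every prime, and $\ell$ is a linear form, then $q+\ell:V\to S$ is surjective.
\end{lemma}

\begin{proof}
There is a bounded even number $u$ such that quadratic forms of dimension $u$ are isotropic over the residue fields at all primes of $R[i]$. In positive characteristic this follows from the theorems of Chevalley and Lang, and in characteristic zero it is Corollary \ref{uinv}.

We use induction on $\dim S$, increasing $\rho$ by a bounded amount at each stage; the zero ring starts the induction. Choose a maximal ideal above each minimal prime. By $u$ applications of $(*)$, there is a free submodule $V_1$ of rank $u$, non-degenerate at these maximal ideals, such that $b$ maps $V$ onto $V_1^*$. Then $V_1^\perp$ is a direct summand, on which $q$ has rank at least $\rho-2u$ everywhere.

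Let $\Sigma$ be the set of elements outside all minimal primes. Over the Artinian ring $\Sigma^{-1}S$, the space $V_1$ contains a hyperbolic pair, by Hensel's lemma. Clearing denominators gives $e,f\in V_1$ with $q(e)=q(f)=0$ and $b(e,f)\in\Sigma$. Choose $\lambda$ lying in exactly those minimal primes that do not contain $\ell(f)$. Then $s=\lambda b(e,f)+\ell(f)\in\Sigma$, and
\[
(q+\ell)(\lambda e+tf+z)=\lambda\ell(e)+ts+(q+\ell)(z)\qquad(t\in S,\ z\in V_1^\perp).
\]
By induction the last term takes every value modulo $s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{doub}]
\emph{Step 1: a representing pair.} We use the classical link between symplectic words and tridiagonal matrices (cf. \cite{BL}). For symmetric $C$ put $s(C)=\left(\begin{smallmatrix}C&1\\-1&0\end{smallmatrix}\right)$. Let $J(C_1,\dots,C_k)$ be the block tridiagonal matrix with the $C_j$ on the diagonal and identity blocks beside it. The first block row of $s(C_1)\cdots s(C_k)$ is $(A_k,A_{k-1})$, where $A_{-1}=0$, $A_0=1$ and $A_k=A_{k-1}C_k-A_{k-2}$. Taking Schur complements for generic $C_j$ shows that $\det J=\det A_k$, and that the last diagonal block of $\adj J$ is $\adj(A_k)A_{k-1}$.

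By (\ref{stav}), each element of $\Sp_4(R)$ is a product of matrices $s(C)$. For $\varphi_l\sigma(a,b)$ we have $A_k=\mathrm{diag}(a,1)$ and $A_{k-1}=\mathrm{diag}(b,0)$. So $J$ and a standard basis vector represent $(a,b)$. Let $V$ be the corresponding free module, and from now on write $b(\ ,\ )$ for its bilinear form. It has corank at most $1$ at every prime. Changing basis, or adding an orthogonal summand of determinant $1$, does not alter the row represented. In particular we may take $\rk V$ large.

\emph{Step 2: an even submodule.} For each $I\in\{0,1\}^d$ add a plane with basis $e_I,f_I$ and matrix $\left(\begin{smallmatrix}x^I&1\\1&0\end{smallmatrix}\right)$, and call the result $V^+$. For each basis vector $e$ of $V$ write $b(e,e)\equiv\sum x^Iu_I^2\pmod2$. The vectors $e+\sum u_Ie_I$ span a free summand $V_0$ of $V^+$, of codimension $2^{d+1}$, on which $b$ is the polar form of a quadratic form $q$. The corank of $q$ is everywhere at most $c=1+2^{d+1}$.

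\emph{Step 3: two equal blocks.} Suppose that $X_1,\dots,X_k,Y_1,\dots,Y_k\in V_0$ have Gram matrix $J_k\oplus J_k$, where $J_k=J(c_1,\dots,c_k)$ with $c_j\in R$. Suppose also that pairing with these vectors maps $V_0$ onto $R^{2k}$, and let $V_k$ be the kernel. Over a residue field, the radical of $V_k$ is the sum of the radicals of $V_0$ and of the span of the $X_j,Y_j$. As $J_k$ has corank at most $1$, the corank of $V_k$ is at most $c+2$.

If $\rk V_k$ exceeds a suitable bound, we can pass from $k$ to $k+1$ as follows. By $(*)$, choose $Z_1,Z_2\in V_k$ such that pairing with them maps $V_k$ onto $R^2$, and let $V'$ be the kernel. Then choose $X^0,Y^0\in V_0$ with
\[
b(X^0,X_k)=b(X^0,Z_1)=b(Y^0,Y_k)=b(Y^0,Z_2)=1,
\]
all their other pairings with the $X_j,Y_j,Z_j$ being zero. (For $k=0$ omit the conditions on $X_k,Y_k$.) Lemma \ref{onto} provides $z\in V'\otimes R[i]$ with $q(X^0+iY^0+z)=0$. Write this isotropic vector as $X_{k+1}+iY_{k+1}$. Then
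\[
q(X_{k+1})=q(Y_{k+1}),\qquad b(X_{k+1},Y_{k+1})=0,
\]
so the Gram matrix keeps its form. The pairings with $Z_1,Z_2$ show that $V_0$ maps onto $R^{2k+2}$.

\emph{Step 4.} The process stops with $k\ge1$ and $\rk V^+-2k$ bounded. The $X_j,Y_j$ span a direct summand of $V^+$, with free complement by the Quillen--Suslin theorem. So $V^+$ has a Gram matrix $T$ with leading block $J_k\oplus J_k$. Put
\[
h=s(c_1)\cdots s(c_k),\qquad T'=J(c_1,\dots,c_k,c_1,\dots,c_k)\oplus1,
\]
with an identity block that makes $T'$ the same size as $T$. Together with the $2k$th basis vector, $T'$ represents the first row of $h^2$. The matrix $T'-T$ is supported in boundedly many rows and the corresponding columns, so it has the form (\ref{pert}).
\end{proof}

\section{Quadratic forms over function fields}\label{quad}

It remains to supply the isotropy bound used in Lemma \ref{onto}. We make no attempt to optimize the constant.

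\begin{proposition}\label{odd}
Over a totally imaginary number field $K$, any $r$ quadratic forms in $n>68r$ variables have a common non-trivial zero in an extension of odd degree.
\end{proposition}

\begin{corollary}\label{uinv}
Over a finitely generated extension $F$ of $\Q(i)$ of transcendence degree $e$, every quadratic form in $N>68\cdot2^e$ variables is isotropic.
\end{corollary}

\begin{proof}
We follow Leep \cite{Le}. Let $K$ be the algebraic closure of $\Q$ in $F$, and choose a basis of $F$, of size $f$, over a rational subfield $K(t_1,\dots,t_e)$. Look for a zero whose coordinates in this basis are polynomials of degree less than $D$ in each $t_j$. This gives at most $f(2D+O(1))^e$ quadratic equations over $K$ in $NfD^e$ unknowns. For large $D$ they have a non-trivial solution in an extension $K'$ of odd degree. So the form is isotropic over the field $F\otimes_KK'$, and hence over $F$ by Springer's theorem.
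\end{proof}

For smooth systems, a Hasse principle with $n$ linear in $r$ is due to Rydin Myerson \cite{RM}. The systems just encountered are very singular, and we replace smoothness by a stability condition. Lemma \ref{stab}(ii) is Kempf's rationality argument \cite{Ke} (cf. \cite{De}), and Lemma \ref{local} adapts the minimization used by Heath-Brown \cite{HB}. Lemma \ref{mean} uses the method of Eskin, Margulis and Mozes \cite{EMM}, which Kim and Yeon \cite{KY} have also applied to systems of quadratic equations.

\subsection*{Stable systems}

Let $q:k^n\to k^r$ be a system of quadratic forms over a field $k$, with polar map $b$. For $\alpha\in k^r$ let $A(\alpha)$ be the matrix of $\alpha\cdot b$. For a subspace $U$ put
\[
\nu(U)=\dim\{\alpha\mid\alpha\cdot b(U,U)=0\}.
\]
The system is \emph{$\kappa$-stable} if $\codim U\ge\kappa\nu(U)$ for all $U$, and \emph{absolutely} $\kappa$-stable if this holds over $\overline k$.

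The function $\nu$ is upper semicontinuous on Grassmannians. So absolute $\kappa$-stability persists over all extension fields and, over a number field, modulo almost all primes. It also passes to direct sums of systems in disjoint variables. Indeed, scaling the summands preserves $\nu$ and degenerates any subspace to a direct sum of subspaces, on which $\nu$ is additive.

For a basis $e$ of $k^n$ and a set $S$ of $r$ pairs $(i,j)$, let $\delta_S(e)$ be the determinant of the vectors $b(e_i,e_j)$, $(i,j)\in S$.

\begin{lemma}\label{stab}
Let $q$ be $\kappa$-stable.

\emph{(i)} For any basis $e$ and reals $w_i\ge0$, there is an $S$ with $\delta_S(e)\ne0$ and $\sum_S(w_i+w_j)\le\frac2\kappa\sum w_i$. If $k$ is a local field and $e$ ranges over a compact set of bases, we can keep $|\delta_S(e)|$ bounded away from $0$.

\emph{(ii)} If $k$ is perfect, then $q$ is absolutely $\kappa/2$-stable.
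\end{lemma}

\begin{proof}
(i) Put $V_t=\langle e_i\mid w_i\le t\rangle$, and let $\mu$ be the least value of $\sum_S(w_i+w_j)$ subject to $\delta_S(e)\neq0$. Choosing $S$ greedily gives
\[
\mu=\int_0^\infty\codim\sum_{t'+t''\le t}\langle b(V_{t'},V_{t''})\rangle\,dt\le\int_0^\infty\nu(V_{t/2})\,dt\le\frac2\kappa\sum w_i.
\]
The last assertion holds because the non-zero $\delta_S(e)$ stay away from $0$ near $e$.

(ii) The formula shows that $\mu$ depends only on the filtration $(V_t)$. On filtrations over $\overline k$ with non-negative weights, consider
\[
f=\mu-\tfrac2\kappa\sum w_i-\sum w_i^2.
\]
For a fixed basis this is a strictly concave function of $w$ tending to $-\infty$, and only finitely many such functions occur. So $f$ has a maximum. Any two filtrations are split by a common basis, so the maximizing filtration is unique. It is therefore Galois invariant and defined over $k$, and (i) gives $f\le0$. Scaling $w$ towards $0$, we get $\mu\le\frac2\kappa\sum w_i$ over $\overline k$. Now give weight $0$ to a basis of $U$ and weight $1$ to the other basis vectors: then $\nu(U)\le\mu\le\frac2\kappa\codim U$.
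\end{proof}

\subsection*{Local zeros}

A zero $x$ of $q$ is \emph{non-singular} if $A(\alpha)x\ne0$ for all $\alpha\ne0$.

\begin{lemma}\label{finite}
An absolutely $4$-stable system over $\mathbb F_Q$ has a non-singular zero if $Q\ge Q_0(n)$.
\end{lemma}

\begin{proof}
At a point $\alpha$ of the locus $\rk A(\alpha)=\rho$, each tangent vector $\beta$ satisfies $\beta\cdot b(U,U)=0$, where $U=\ker A(\alpha)$. So this locus has dimension at most $\rho/4$, and $O_n(Q^{\rho/4})$ rational points. The mean of a non-trivial additive character of a quadratic form of rank $\rho$ has modulus at most $Q^{-\rho/2}$. Hence $q$ has $Q^{n-r}(1+O_n(Q^{-1/4}))$ zeros.

For $U$ as above, $\rk A(\beta)|_U\ge\rk A(\beta)-2\rho$. So the number of zeros in $U$ is at most
\[
Q^{n-\rho-r}\sum_\beta Q^{-\frac14\rk A(\beta)|_U}\le Q^{n-r-\rho/2}\sum_\beta Q^{-\frac14\rk A(\beta)}\ll_nQ^{n-r-\rho/2}.
\]
Summing over $\alpha\ne0$, we find only $O_n(Q^{n-r-1/4})$ singular zeros.
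\end{proof}

\begin{lemma}\label{local}
A $34$-stable system over a $p$-adic field has a non-singular zero over every unramified extension of sufficiently large degree.
\end{lemma}

\begin{proof}
Let $\pi$ be a uniformizer and fix a lattice $L_0$. For a lattice $L\subseteq L_0$, let $M(L)$ be the lattice spanned by $q(L)$; it contains $b(L,L)$. Apply Lemma \ref{stab}(i) to a basis of $L_0$ adapted to $L$. It shows that the integer
\[
17\len(M(L_0)/M(L))-\len(L_0/L)
\]
is bounded above. Choose $L$ to maximize it, and consider the reduced system $\bar q:L/\pi L\to M(L)/\pi M(L)$.

Let $U\subseteq L/\pi L$ have codimension $c$, and put $\nu=\nu(U)$. Over a finite field, a quadratic form with zero polar form is the square of a linear form (zero in odd characteristic). So $\nu$ independent combinations of the forms in $\bar q$ vanish on a subspace of codimension at most $c+\nu$. Comparing its inverse image with $L$ gives $17\nu\le c+\nu$. Thus $\bar q$ is $16$-stable, hence absolutely $8$-stable. Apply Lemma \ref{finite} and Hensel's lemma.
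\end{proof}

\subsection*{A mean value}

Let $q$ now be an absolutely $34$-stable system with integer coefficients and $r\ge1$. Implied constants may depend on $q$. On $\RR^n\times\RR^n$ define
\[
g_{P,\alpha}(x,y)=(x/P,\ P(y+A(\alpha)x)),\qquad\Lambda_{P,\alpha}=g_{P,\alpha}\Z^{2n}.
\]
For a lattice $\Lambda$ let $\Delta(\Lambda)$ be the maximum of $1/\covol L$ over its subgroups $L$, with $\covol0=1$.

\begin{lemma}\label{mean}
For $P\ge1$ we have $\int_{[0,1]^r}\Delta(\Lambda_{P,\alpha})^{1/4}d\alpha\ll_\varepsilon P^{n/4-2r+\varepsilon}$.
\end{lemma}

\begin{proof}
\emph{Step 1.} For a real $n\times n$ matrix $B$ put $H(B)=\det(1+B\tr B)^{1/2}$. We show that, uniformly in $B$,
\begin{equation}\label{Hint}
\int_{\RR^r}H(A(\alpha)+B)^{-1/8}d\alpha\ll1.
\end{equation}
The map $F(\alpha)=(A(\alpha)-\sqrt{-1})^{-1}$ is injective. Its image is a bounded semialgebraic set of dimension $r$, so it has finite $r$-dimensional volume. Its derivative is $\beta\mapsto-FA(\beta)F$. Take an orthonormal eigenbasis $e$ of $A(\alpha)$, with eigenvalues $\sigma_j$, and put $w_j=\frac12\log(1+\sigma_j^2)$. The $(i,j)$ entry of the derivative has modulus $\exp(-w_i-w_j)|\beta\cdot b(e_i,e_j)|$. By Lemma \ref{stab}(i), the Jacobian of $F$ is $\gg H(A(\alpha))^{-1/17}$, so the latter function is integrable.

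Thus $H(A(\alpha))\le X$ on a set of measure $O(X^{1/17})$. Since $H(B)$ is comparable to the largest minor of $B$ (including the empty one), $H(B-B')\ll H(B)H(B')$. Taking differences, we see that $H(A(\alpha)+B)\le X$ on a set of measure $O(X^{2/17})$. As $2/17<1/8$, this gives (\ref{Hint}).

\emph{Step 2.} Let $T\ge1$ and $\alpha\in[0,1]^r$. For a subspace $E\subseteq\RR^{2n}$, let $J_E$ be the factor by which $g_{T,\alpha}$ multiplies volume on $E$. We show that, uniformly in $E$ and $T$,
\begin{equation}\label{Jint}
\int_{[0,1]^r}J_E^{-1/4}d\alpha\ll T^{n/4-2r}.
\end{equation}
Fix $C>2\max\|A(\alpha)\|$. Diagonalizing $|x|^2$ on $E$, write $E=E_0\oplus E_1$ with $|y|\le C|x|$ on $E_0$ and $|y|\ge C|x|$ on $E_1$. Let $n_0,n_1$ be the dimensions. Then $E_0$ lies in the graph of a matrix $B$ with $\|B\|\le C$. The singular values of $g_{T,\alpha}$ are $\gg T^{-1}$ and $\ll T$, and it stretches each vector of $E_1$ by a factor $\gg T$. Comparing $E$ with $E_1$ and with $E_0$, and $E_0$ with the graph, we obtain
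\[
J_E\gg T^{n_1-n_0},\qquad J_E\gg T^{-n_1}J_{E_0},\qquad T^{n-n_0}J_{E_0}\gg T^{-n}H(T^2(A(\alpha)+B)).
\]
Hence $(T^nJ_E)^2\gg H(A(T^2\alpha)+T^2B)$, and (\ref{Jint}) follows from (\ref{Hint}).

\emph{Step 3.} Fix $T$, choose $\Omega$ with $\Omega^{-1}\le J_E\le\Omega$ for all $E$ and $\alpha\in[0,1]^r$, and let $0<\eta<\Omega^{-2}$. For $L\le\Lambda$ of rank $j$ put $\psi(L)=\eta^{j(2n-j)}/\covol L$, and let $f(\Lambda)=\max\psi(L)$. Then $f\asymp_T\Delta$. For distinct primitive $L,L'$ of equal rank, the inequality $\covol(L\cap L')\covol(L+L')\le\covol L\covol L'$ gives
\[
f(\Lambda)^2\ge\psi(L\cap L')\psi(L+L')\ge\eta^{-2}\psi(L)\psi(L').
\]
So in each rank at most one primitive $L$ has $\psi(L)\ge\Omega^{-2}f(\Lambda)$. Only these subgroups can give the maximum for $g_{T,\beta}\Lambda$. By (\ref{Jint}),
\[
\int_{[0,1]^r}f(g_{T,\beta}\Lambda)^{1/4}d\beta\le C'T^{n/4-2r}f(\Lambda)^{1/4},
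\]
with $C'$ independent of $T$ and $\Lambda$.

Now $g_{T,\beta}\Lambda_{P,\alpha}=\Lambda_{TP,\alpha+\beta/P^2}$, and $\Lambda_{P,\alpha}$ depends only on $\alpha$ modulo $\Z^r$. So $I(P)=\int_{[0,1]^r} f(\Lambda_{P,\alpha})^{1/4}d\alpha$ satisfies $I(TP)\le C'T^{n/4-2r}I(P)$. Take $T>1$ with $T^\varepsilon\ge C'$ and iterate.
\end{proof}

\subsection*{Rational zeros}

\begin{lemma}\label{hasse}
If $q$ has non-singular zeros over $\RR$ and over every $\Q_p$, then it has a non-trivial rational zero.
\end{lemma}

\begin{proof}
Let $\omega\ge0$ be smooth and positive at a non-singular real zero, with compact support on which $q$ is a submersion. In particular $\omega(0)=0$. With $\mathrm e(t)=\exp(2\pi\sqrt{-1}t)$, put
\[
s(\alpha)=P^{-n}\sum_{x\in\Z^n}\omega(x/P)\mathrm e(\alpha\cdot q(x)).
\]
We must show that $\int_{[0,1]^r}s\ne0$ for large $P$. Let $N(\Lambda)$ count the points of $\Lambda$ in the open unit box, so that $N\ll\Delta$. Squaring and applying Poisson summation gives
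\[
|s(\alpha)|^2\ll P^{-n}\sum_{\lambda\in\Lambda_{P,\alpha}}(1+|\lambda|)^{-3n}\ll P^{-n}N(\Lambda_{P,\alpha}).
\]
By Lemma \ref{mean},
\begin{equation}\label{half}
\int_{[0,1]^r}|s|^{1/2}\ll P^{-2r+\varepsilon}.
\end{equation}

\emph{Minor arcs.} Fix a small $\delta>0$. The major arcs are the boxes $|\alpha-a/k|\le P^{4r\delta-2}$, with $k\le P^{4r\delta}$ and $\gcd(a_1,\dots,a_r,k)=1$. Suppose that $|s(\alpha)|\ge P^{-\delta}$, and put $X=P^{3\delta}$. Davenport's shrinking lemma (\cite{Da}, Lemma 12.6) gives
\[
\#\{h\in\Z^n\mid|h|<X,\ \mathrm{dist}(A(\alpha)h,\Z^n)<XP^{-2}\}\gg(X/P)^nN(\Lambda_{P,\alpha})\gg X^{n-1}P^\delta.
\]
The Jacobian of $q$ has rank less than $r$ at only $O(X^{n-1})$ of these points. At any other, Cramer's rule gives $1\le k\ll X^r$ with $\mathrm{dist}(k\alpha,\Z^r)\ll X^rP^{-2}$, so $\alpha$ is on a major arc. By (\ref{half}), the minor arcs contribute $O(P^{-2r-\delta/2+\varepsilon})$.

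\emph{Major arcs.} Put $S_k(a)=k^{-n}\sum_{x\bmod k}\mathrm e(a\cdot q(x)/k)$ and $I(\gamma)=\int\omega\,\mathrm e(\gamma\cdot q)$. Summing over residue classes gives, for $k\le P$,
\begin{equation}\label{major}
s(a/k+\beta)=S_k(a)I(P^2\beta)+O\big(k(1+P^2|\beta|)/P\big).
\end{equation}
Since $q$ is a submersion on the support of $\omega$, the function $I$ decreases rapidly and $\int I>0$.

To sum the singular series, take $P=Q^{2r+3}$. Apply (\ref{half}) and (\ref{major}) on the disjoint boxes $|\alpha-a/k|\le cP^{-2}$ with $k\le Q$, where $c$ is so small that $|I(P^2\beta)|\gg1$ on them. The result is
\[
\sum_{k\le Q}\sum_a|S_k(a)|^{1/2}\ll_\varepsilon Q^\varepsilon.
\]
Also $|S_k(a)|^2\le k^{-n}\#\{h\bmod k\mid A(a)h\equiv0\}\ll1/k$, because the polar forms are linearly independent and $a$ is primitive modulo $k$. So the terms with $Q/2<k\le Q$ contribute $O(Q^{-1/4+\varepsilon})$, and $\mathfrak S=\sum_{k,a}S_k(a)$ converges absolutely. It is thus the absolutely convergent product of the $p$-adic densities, which are positive by Hensel's lemma. For small $\delta$, (\ref{major}) now yields $\int s\sim P^{-2r}\mathfrak S\int I>0$.
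\end{proof}

\begin{proof}[Proof of Proposition \ref{odd}]
Choose $U\subseteq K^n$ maximizing $68\nu(U)-\codim U$. Then $\codim U\le68r<n$. Restrict the system to $U$ and discard the combinations that vanish there. By maximality what remains is $68$-stable, hence absolutely $34$-stable. We may assume that at least one form remains.

By Lemma \ref{finite} and Hensel's lemma, there are non-singular zeros at almost all finite places. Choose $K'/K$ of large odd degree in which the other finite places are inert. By Lemma \ref{local} there are non-singular zeros at all finite places of $K'$, and so also over $\mathbb C$.

Restrict scalars from $K'$ to $\Q$. Over $\mathbb C$ the new system is a direct sum of conjugates of the old one, so it is absolutely $34$-stable. It has non-singular zeros over all $\Q_p$, and over $\RR$ because $K'$ is totally imaginary. Lemma \ref{hasse} gives a non-trivial zero over $K'$.
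\end{proof}

\section{Appendix}

The relations (\ref{menA}) and (\ref{menC}) are those of Mennicke and of Bass, Milnor and Serre \cite{BMS}. We check that they need only boundedly many root elements. Let $k=\left(\begin{smallmatrix}a&c\\\gamma&\delta\end{smallmatrix}\right)\in\SL_2$ and $n=\sigma(a,b)$. By (\ref{normal}), we may conjugate any factor by a Weyl group representative.

In $\SL_3$, the first two rows of $\mathrm{diag}(k,1)\,\mathrm{diag}(1,n)$ are $(a,ac,bc)$ and $(\gamma,a\delta,b\delta)$. Subtracting $c$ times the first column from the second turns them into $(a,0,bc)$ and $(\gamma,1,b\delta)$. Clearing the second row and column leaves $\sigma(a,bc)$ in the corners.

In $\Sp_4$, use coordinates $(p_1,p_2,q_1,q_2)$. Let $\varphi_l$ act on $(p_1,q_1)$ and let $\varphi_s(k)=\mathrm{diag}(k,(k\tr)^{-1})$. Multiply $\varphi_s(k)$ on the right by $n$, acting on $(p_2,q_2)$, and then by the root element $p_2\mapsto p_2-cp_1$, $q_1\mapsto q_1+cq_2$. The first two rows become $(a,0,bc^2,bc)$ and $(\gamma,1,*,*)$. Three more root elements turn the second row into $(0,1,0,0)$, without changing the entries $a$ and $bc^2$. The stabilizer of this vector is the semidirect product of $\varphi_l(\SL_2)$ with a product of three root subgroups, and the $\SL_2$-component of our matrix is $\sigma(a,bc^2)$.

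\end{document}
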